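# UNCOUNTABLY MANY HYPERFINITE SUBFACTORS WITH THE SAME STANDARD INVARIANT AT INDEX 4.026…

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the Temperley–Lieb–Jones standard invariant of index $\lambda>4$ is realized by a commuting square subfactor, then it is realized by continuum many non-isomorphic subfactors of the hyperfinite II$_1$ factor. This applies at $\lambda=\|E_{10}\|^2=4.026\ldots$, the smallest known index above $4$ of an irreducible hyperfinite subfactor. It also proves the conjectured converse of Popa's classification theorem for all irreducible commuting square subfactors of index less than $3+\sqrt5$. The proof deforms a connection by a free Brownian motion until it acquires a spectral gap.

## 0. Introduction

By Popa's theorem [Po1], a subfactor of the hyperfinite II$_1$ factor $\mathcal R$ is determined by its standard invariant when that invariant is amenable, and in particular when the index is at most $4$. Popa conjectured that every non-amenable standard invariant which occurs in $\mathcal R$ occurs more than once ([Po1, 5.4.7], [Po3, 6.3.3]). A basic question is how soon after index $4$ the classification breaks down.

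Bisch, Nicoara and Popa [BNP] found continuous families of irreducible subfactors with the same standard invariant at index $6$. Brothier and Vaes [BV] showed that the classification at that index is wild, and recorded the uniqueness of hyperfinite $A_\infty$ subfactors as an open problem. Recently Bisch and Nicoara [BN] constructed continuum many $A_\infty$ subfactors at every integer index $\ge5$ and, using [WW], at every real index $\ge20$. All these constructions use a non-amenable group generated by finite groups, acting either on an intermediate subfactor or on five leaves of a graph. They do not reach below index $5$.

We show that every index $\lambda>4$ which carries one commuting square subfactor with principal graph $A_\infty$ carries continuum many hyperfinite $A_\infty$ subfactors. Nothing else is assumed about the commuting square. In particular, the classification already fails at Ocneanu's index $\|E_{10}\|^2=4.026\ldots$. This is the smallest squared graph norm above $4$, so it is the first possible index if, as Popa conjectures in [Po3], all indices of irreducible hyperfinite subfactors are squared graph norms. The converse of Popa's theorem for arbitrary standard invariants remains open.

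The construction has two ingredients. The first is a way to create spectral gap without a group. We move a connection by free Brownian motion along approximate cocycles. The error in biunitarity can be made arbitrarily small, while the time of the motion, and hence the gap it produces, stays fixed. The second is an invariant: the dimensions of Følner subspaces for Popa's algebra $C^*(M,e_N,JMJ)$ from [Po2].

Towers whose squares change from row to row and have spectral gap appear in [BN], and approximately commuting squares appear in [WW]. Our cocycles are modelled on the weight one annular Temperley–Lieb modules of [JR] and on Fell's absorption principle. The norm estimate for the motion adapts an argument of Biane and Speicher [BS].

Section 1 sets up connections and the free probability we need. Section 2 states the main result (theorem 2.1), gives examples, and contains the proof.

## 1. Preliminaries

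Fix a finite connected bipartite graph $\Gamma$ with vertex set $I=I_0\sqcup I_1$ and norm $\delta=q+q^{-1}$, $0<q<1$. Let $\mu$ be its Perron–Frobenius vector, scaled so that $\sum\mu_x\mu_y=1$, the sum being over pairs of equal parity. Put $\sigma=\sum_{I_0}\mu_x^2=\sum_{I_1}\mu_x^2$. The letters $C,c$ denote positive constants depending only on $\Gamma$. For operators, $O(\cdot)$ refers to the operator norm.

**1.1 Graded spaces.** A *graded space* is a Hilbert space $H=\bigoplus_{x,y\in I}H_{xy}$, and $(H\otimes H')_{xz}=\bigoplus_yH_{xy}\otimes H'_{yz}$. For a basis vector $i\in H_{xy}$ put $s(i)=x$, $t(i)=y$ and $r_i=\mu_y/\mu_x$. The partial traces are
$$(\mathrm{Tr}^l_HA)_{kk'}=\sum_ir_i^{-1}A_{ik,ik'},\qquad(\mathrm{Tr}^r_HA)_{kk'}=\sum_ir_iA_{ki,k'i}.$$
Let $X$ have the oriented edges of $\Gamma$ as basis, and define $R:1\to X\otimes X$ by $R(1_x)=\sum_{s(e)=x}r_e^{1/2}e\otimes\bar e$. The *TL morphisms* are those generated by $R$, $R^*$ and the two parity projections. They are closed under rotation, and partial traces are cyclic with respect to them.

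Let $X_j\subset X^{\otimes j}$ be the range of the Jones–Wenzl projection and $d_j=[j+1]_q$ its dimension. Then $d_{j-1}\le qd_j$ and $d_{j-1}d_{j+1}=d_j^2-1$. The decomposition $X_j\otimes X=X_{j+1}\oplus X_{j-1}$ is given by the inclusion $\iota_j$ and the isometry
$$\kappa_j=(d_{j-1}/d_j)^{1/2}(\iota_{j-1}^*\otimes1)(1\otimes R).$$
Let $\iota'_j,\kappa'_j$ be their mirror images, with values in $X\otimes X_j$. Put $v_j^+=\iota_j\iota_j'^*$ and $v_j^-=\kappa_j\kappa_j'^*$.

**Lemma 1.2.**

(a) $(\kappa_j^*\otimes1)(1\otimes R)=(d_{j-1}/d_j)^{1/2}\iota_{j-1}$.

(b) $(\kappa'_j\otimes1)\iota_{j-1}=(1\otimes\iota_j)\kappa'_{j+1}+O(q^j)$.

(c) $(\iota_j'^*\otimes1)(1\otimes\iota_j)=v^+_{j+1}+O(q^j)$.

*Proof.* Part (a) is the zig-zag identity. The two morphisms in (b) are isometries defined on $X_j$, with inner product $(d_{j-1}d_{j+1})^{1/2}/d_j=(1-d_j^{-2})^{1/2}$. The left side of (c) is $v^+_{j+1}+\theta v^-_{j+1}$, where $\theta$ is the inner product of $(1\otimes\iota_j)\kappa'_{j+1}$ with $(\iota'_j\otimes1)\kappa_{j+1}$. The latter is orthogonal to the left side of (b), so $\theta=O(q^j)$. ∎

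**1.3 Boxes and connections.** Let $V$ be a graded space supported on pairs of equal parity. Let $\mathcal M\subset B(V)$ be a von Neumann algebra containing the projections $p_{xy}$ onto the $V_{xy}$. A *box* is a graded operator $b:Y\otimes V\to V\otimes Y'$ with entries $b_{ik}\in p_{s(i)s(k)}\mathcal Mp_{t(i)t(k)}$, for $i\in Y$ and $k\in Y'$. Products and conjugates are defined by
$$b\cdot b'=(b\otimes1)(1\otimes b'),\qquad b^\sharp_{\bar i\bar k}=(r_k/r_i)^{1/2}b_{ik}^*.$$
We omit the identity of $V$ when composing with TL morphisms.

A *connection* is a unitary box $U=(u_{ef})$ with $Y=Y'=X$. Its *defect* is $\|(U\cdot U)R-R\|$. Defect zero means $U=U^\sharp$, which is Ocneanu's biunitarity. In general, multiplying by $U^*$ shows that $\|U-U^\sharp\|$ is at most $C$ times the defect, and likewise for 2-norms.

For $a:Y\otimes V\to Y'\otimes V$ put
$$\rho(a)=(1\otimes U^*)(a\otimes1_X)(1\otimes U):Y\otimes X\otimes V\to Y'\otimes X\otimes V.$$
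The map $\rho$ is multiplicative and commutes with left partial traces.

Boxes with $Y=Y'=X$ on $V$ and $V'$ have a tensor product on $V\otimes V'$, with entries $\sum_fb_{ef}\otimes b'_{fg}$. Such a box also has a *mirror image* on $\bar V$, with $(f,e)$ entry $(r_f/r_e)^{1/2}\overline{b_{ef}}$. Call $b$ a *bicontraction* if $\|b\|,\|b^\sharp\|\le1$. Tensor products, mirror images and graded compressions of bicontractions are bicontractions.

If a finite dimensional $V$ carries a connection, then the matrix $(\dim V_{xy})$ commutes with the adjacency matrix. Hence $\mu$ is a left and right eigenvector for it, with an eigenvalue $c_V$.

**1.4 Covariance.** Suppose $\mathcal M$ has a faithful normal trace with $\tau(p_{xy})=\mu_x\mu_y$. We also write $\tau$ for $\mathrm{Tr}\otimes\tau$ on matrices.

A set of boxes whose legs are tensor powers of $X$ generates a *system* of *planar* boxes. It is closed under products, conjugates, composition with TL morphisms on either side, linear combinations and norm limits. An operator $Y_1\otimes V\otimes Y_2\to Y_3\otimes V\otimes Y_4$, where the $Y_i$ are ranges of TL projections, is called planar if bending its legs with $R$ gives a planar box. Compositions, adjoints and partial traces of planar operators are planar.

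The system is *covariant* if, for every planar box $b$, the array $\tau(b_{ik})/\mu_{s(i)}\mu_{s(k)}$ is a finite sum of arrays $\xi(i)\xi'(k)$, where $\xi:1\to X^{\otimes n}$ and $\xi':1\to X^{\otimes n'}$ are TL morphisms.

A *commuting square subfactor* is one obtained by iterating the basic construction on a nondegenerate commuting square of finite dimensional algebras with connected inclusions and Markov trace [JS].

**Lemma 1.5.** *Suppose that a commuting square subfactor of index $\lambda>4$ has principal graph $A_\infty$. Then there are a graph $\Gamma$ with $\delta^2=\lambda$ and connections on finite dimensional spaces $V^{(m)}$, with $\dim V^{(m)}\to\infty$, such that the following holds. In the tracial ultraproduct $\mathcal M=\prod_\omega B(V^{(m)})$ we have $\tau(p_{xy})=\mu_x\mu_y$, and the limit connection $U_0$ has defect zero and generates a covariant system.*

*Proof.* Let $(A_{k,n})$ be the grid of basic constructions, so that $k\to\infty$ gives the Jones tower. Let $\Gamma$ be the graph of $A_{0,0}\subset A_{0,1}$. Rows $0$ and $2$ define a connection $U$ of defect zero on a finite dimensional space $V$. On the graded endomorphisms of $X^{\otimes n}$ consider
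$$\Phi_V(a)=c_V^{-1}\mathrm{Tr}^l_V\big(U^{\cdot n}(a\otimes1)(U^{\cdot n})^*\big).$$
The two parity summands of this algebra are $A_{0,0}'\cap A_{0,n}$ and $A_{0,1}'\cap A_{0,n+1}$. Since row $2$ is the reflection of row $0$, we have $\Phi_V=\Phi^*\Phi$, where $\Phi$ is the expectation onto the corresponding relative commutant in row $1$.

By Ocneanu's compactness theorem [JS, §5.7], the elements lying in both relative commutants are exactly the higher relative commutants of the subfactor and of its dual. Here these are the TL morphisms. So $\Phi_{V^{\otimes m}}=\Phi_V^m$ converges to the orthogonal projection onto the TL morphisms.

Take $V^{(m)}=V^{\otimes m}$, doubling $V$ if necessary so that the dimensions grow. The case $n=0$ gives $\tau(p_{xy})=\mu_x\mu_y$. Since $U=U^\sharp$, covariance need only be checked on the powers $U_0^{\cdot2n}$. After bending legs, their traces are the matrix coefficients of this projection. ∎

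From now on all systems are covariant.

**Lemma 1.6.** *Let $B:X_n\otimes Y\otimes V\to Y'\otimes V\otimes X_l$ be planar, with blocks $B_{ik}:(Y\otimes V)_{t(i)t(k)}\to(Y'\otimes V)_{s(i)s(k)}$. Let $B'$ be another such operator, with indices $n',l'$. Then $\tau(B_{ik}B'^*_{i'k'})=0$ unless $(n,l,i,k)=(n',l',i',k')$, and*
$$\tau(B_{ik}B_{ik}^*)=[B]\,\mu_{t(i)}\mu_{s(k)},$$
*where $[B]$ depends only on $B$ and the parity of $s(i)$. Moreover*
$$[B]\,d_l\,\mu_{t(i)}\mu_y=\sum_{t(k)=y}\tau(B_{ik}^*B_{ik}).\tag{1}$$
*If $Y=Y'=1$, then $[B]\le\|B\|^2/\max(d_n,d_l)$.*

*Proof.* Let first $Y=Y'=1$. There is no nonzero TL morphism $1\to X_n\otimes X_{n'}$ unless $n=n'$. In that case, for each parity, its coefficients are proportional to $\delta_{ii'}r_i^{1/2}$. Covariance of $B\cdot B'^\sharp$ now gives the orthogonality and the stated weights.

In general, bend the legs first. Summing over $Y$ is then a cap, and summing over $Y'$ is a rotation followed by a cap. Both preserve TL morphisms, so the same argument applies.

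Summing over $k$ gives (1). Summing over $k$, or over $i$, gives the last assertion. ∎

**1.7 Noise.** Let $\mathcal P\subset\mathcal M$ be a von Neumann subalgebra containing the entries of a system, and let $E=E_{\mathcal P}$. Let $(c^y_{ee'})$ be a standard free circular family which is free from $\mathcal P$. The associated *noise* is the operator $G=\bigoplus G^{xy}$ on $X\otimes V$ with entries
$$G^{xy}_{ee'}=(\mu_x\mu_y)^{-1/2}p_{t(e)y}\,c^y_{ee'}\,p_{t(e')y},\qquad s(e)=s(e')=x.$$
For a matrix $z$ over $\mathcal P$ acting on $(X\otimes V)_{xy}$ we have
$$E(G^{xy}zG^{xy*})=E(G^{xy*}zG^{xy})=\tau(z)/\mu_x\mu_y,\tag{2}$$
and all other covariances vanish.

Adjoining $G$ preserves covariance. Indeed, expand a trace by the free Wick formula. By (2), an innermost pair of noises is replaced by two nested caps around the trace array of the box they enclose, and this array is TL. Now use induction on the number of noises.

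An operator is *elementary of level $j$ and size $\theta$* if it has the form
$$\psi=\mathrm{Tr}^l_H\big(B^*(G\otimes1_{H'})B'\big):Y'\otimes V\to Y\otimes V.$$
Here $B:H\otimes Y\otimes V\to X\otimes V\otimes H'$ and $B':H\otimes Y'\otimes V\to X\otimes V\otimes H'$ are planar over $\mathcal P$, with $\|B\|\|B'\|\le\theta$. The spaces $H,H'$ are sums of boundedly many $X_n$ with $|n-j|\le5$, and $Y,Y'$ are tensor powers of $X$ of bounded length.

This form is preserved by multiplication by planar operators over $\mathcal P$. It is preserved by $\rho$, which replaces $H'$ by $H'\otimes X$. It is also preserved by $\psi\mapsto1_X\otimes\psi=\mathrm{Tr}^l_X(R\psi R^*)$, which replaces $H$ by $H\otimes X$.

**Lemma 1.8.** *If $H=X_n$ and $H'=X_l$, then $E(\psi\psi^*)=[B']\,\mathrm{Tr}^l_H(B^*B)$.*

*Let $\phi=\sum_j\phi_j$, where $\phi_j$ is a sum of boundedly many elementary operators of level $j$ and size $\theta_j$. Then for every positive planar $\Theta$ over $\mathcal P$,*
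$$\|E(\phi\Theta\phi^*)\|,\ \|E(\phi^*\Theta\phi)\|\le C\,\tau(\Theta)\sum_j\theta_j^2,\qquad\|\phi\|^2\le C\sum_j\theta_j^2.$$

*Proof.* For irreducible $H,H'$ we have $\psi=\sum_{i,k}r_i^{-1}B_{ik}^*G^{s(i)s(k)}B'_{ik}$. The first formula follows from (2) and lemma 1.6.

Replace $B'$ by $B'(1\otimes\Theta^{1/2})$. By (1), its constant $[\,\cdot\,]$ is at most $C\|B'\|^2\tau(\Theta)/d_l$, while $\|\mathrm{Tr}^l_H(B^*B)\|\le d_n\|B\|^2$. This proves the bound for one term. Terms with different $(n,l)$ are orthogonal for $E$ by lemma 1.6, and each $(n,l)$ occurs boundedly often. The same holds for $\phi^*$.

Finally, writing circular elements as sums of creation and annihilation operators gives $\|\phi\|\le\|E(\phi\phi^*)\|^{1/2}+\|E(\phi^*\phi)\|^{1/2}$. ∎

**Lemma 1.9.** *Let $\mathcal M=\prod_\omega M_{N_m}(\mathbb C)$. Suppose we are given countably many sequences of subspaces of $M_{N_m}(\mathbb C)$, each of dimension $o(N_m^2)$. Let $\mathcal P$ be the smallest von Neumann subalgebra such that $L^2(\mathcal P)$ contains every element of $L^2(\mathcal M)$ represented in one of these sequences. Then $\mathcal M$ contains a free circular family which is free from $\mathcal P$.*

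*Proof.* We may assume that $\mathcal P$ contains a free circular family. It then suffices to conjugate it by a Haar unitary free from $\mathcal P$.

Fix a word in a Haar distributed unitary matrix and in bounded Lipschitz functions of the real and imaginary parts of finitely many matrices. Let these matrices range over 2-norm balls in the given subspaces. The trace of the word is uniformly Lipschitz in them, and the balls have $\eta$-nets of size $\exp(o(N_m^2))$.

For each point of the net, the trace is within $\eta$ of its free value outside an event of probability $\exp(-c'N_m^2)$. This follows from asymptotic freeness and concentration on the unitary group ([Vo], [AGZ, §4.4]). A union bound and a diagonal argument finish the proof. ∎

**1.10 The adjoint box.** Let $L=L(V)$ be the $L^2$-space of the elements of $\mathcal M$ which preserve the right grading. We use the trace $\tilde\tau(a)=\sigma^{-1}\sum\mu_y\tau(ap_{xy})$, or $c_V^{-1}\sum\mu_y\mathrm{Tr}(ap_{xy})$ when $V$ is finite dimensional.

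Put $p_x=\sum_yp_{xy}$, so that $\tilde\tau(p_x)=\mu_x$. Grade $L$ by $L_{xx'}=p_xLp_{x'}$, and let $L^0$ be the orthogonal complement of the $p_x$. For $a\in L$, the matrix $\rho(a)=U^*(a\otimes1)U$ has entries
$$D_{ee'}(a)=\sum_fu_{ef}^*au_{e'f},\qquad\sum_{e,e'}\|D_{ee'}(a)\|^2=\delta\|a\|^2.$$
The *adjoint box* on $L$ is $k_{ee'}=r_{e'}^{-1/2}D_{ee'}^*$, that is,
$$k_{ee'}(a)=r_{e'}^{-1/2}\sum_fr_f\,u_{ef}\,a\,u_{e'f}^*.\tag{3}$$
Its conjugate $k^\sharp$ is given by the same formula with $U^\sharp$.

For finite dimensional $W$ and $V$ we have $L(W\otimes V)=W\otimes L(V)\otimes\bar W$, with squared norms divided by $c_W$. By (3), its adjoint box is the tensor product of the connection of $W$, the adjoint box of $V$, and the mirror image of the connection of $W$.

Given a bicontraction $z$ on a finite dimensional graded space $Z$, put
$$\chi=\sum_{e,e'}k_{ee'}\otimes z_{e'e}\quad\text{on}\quad L\odot Z=\bigoplus_{x,x'}L_{xx'}\otimes Z_{x'x}.$$
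Then $\chi^*=\sum k^\sharp_{ee'}\otimes z^\sharp_{e'e}$. Let $\chi^+$ be the part of the sum with $s(e)\in I_0$.

Put $\Delta(\xi)=\delta\|\xi\|^2-\mathrm{Re}\langle\chi\xi,\xi\rangle$. We say that $U$ *has gap $\gamma$* if $\Delta(\xi)\ge\gamma\|\xi\|^2$ for all such $z$ and all $\xi\in L^0\odot Z$.

Define $\zeta(\xi)_{ee'}=r_{e'}^{-1/2}z_{e'e}\xi$. Then $\|\zeta\xi\|^2\le\delta\|\xi\|^2$ and $\mathrm{Re}\langle\chi\xi,\xi\rangle=\mathrm{Re}\langle\rho\xi,\zeta\xi\rangle$. Hence
$$2\Delta(\xi)=\|\rho\xi-\zeta\xi\|^2+\big(\delta\|\xi\|^2-\|\zeta\xi\|^2\big).\tag{4}$$
In particular every connection has gap $0$.

## 2. The construction

The main result of this article is the following.

**Theorem 2.1.** *Let $\lambda>4$ be the index of a commuting square subfactor with principal graph $A_\infty$. Then there are inclusions $N_S\subset M_S$ of hyperfinite II$_1$ factors, indexed by the infinite sets $S\subset\mathbb N$, which all have index $\lambda$ and principal graph $A_\infty$. Two of them are non-isomorphic whenever the symmetric difference of the sets is infinite. None of them is isomorphic to its tensor product with $\mathcal R$.*

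Before the proof we give examples. Ocneanu constructed an irreducible commuting square subfactor of index $\|E_{10}\|^2$ (see [Sc]). Its principal graph is $A_\infty$ by Haagerup's theorem [Ha]. Further examples of small index are in [Sc] and [BC]. More generally, every irreducible subfactor with index in $(4,3+\sqrt5)$ has finite depth or principal graph $A_\infty$ ([JMS], [AMP]). Combining this with [Po1] gives:

**Corollary 2.2.** *There are continuum many non-isomorphic irreducible hyperfinite subfactors of index $4.026\ldots$ with the same standard invariant. The standard invariant of an irreducible commuting square subfactor of index less than $3+\sqrt5$ has exactly one hyperfinite realization if it is amenable, and continuum many otherwise.*

We turn to the proof. Let $\Gamma$ and $\mathcal M$ be as in lemma 1.5. In lemmas 2.3–2.6, $U$ is a connection in a covariant system, of defect at most $\varepsilon$, and $\varepsilon>0$ is sufficiently small. Put $K=4\lfloor c_0/\varepsilon\rfloor$, where $c_0\le1$ is a constant to be fixed in lemma 2.5.

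Let $A_j:X_j\otimes V\to V\otimes X_j$ be the compression of $U^{\cdot j}$, so that $A_{j+1}=\iota_j^*(A_j\cdot U)\iota_j$. The point of the next lemma is that, because $q<1$, its first error term does not grow with $j$.

**Lemma 2.3.** *For all $j\ge1$,*
$$A_j\cdot U=\iota_jA_{j+1}\iota_j^*+\kappa_jA_{j-1}\kappa_j^*+O(\varepsilon).$$
*Moreover $1-Cj\varepsilon^2\le A_j^*A_j\le1$ and $\|A_j^\sharp\|\le(1+C\varepsilon)^j$.*

*Proof.* Put $\varepsilon_j=\|(A_j\cdot U)\kappa_j-\kappa_jA_{j-1}\|$ and $\ell_j=\iota_j^*(A_j\cdot U)\kappa_j$, so that $\|\ell_j\|\le\varepsilon_j$. We have
$$A_j\iota_{j-1}^*=\iota_{j-1}^*(A_{j-1}\cdot U)-\ell_{j-1}\kappa_{j-1}^*.$$
Insert this in $(A_j\cdot U)\kappa_j=(d_{j-1}/d_j)^{1/2}\big((A_j\iota_{j-1}^*)\cdot U\big)(1\otimes R)$. The first term gives $\kappa_jA_{j-1}$ up to $\varepsilon$. By lemma 1.2(a), the second has norm at most $(d_{j-2}/d_j)^{1/2}\|\ell_{j-1}\|$. Thus $\varepsilon_j\le\varepsilon+q\varepsilon_{j-1}$, and so $\varepsilon_j\le\varepsilon/(1-q)$.

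The same computation with $R^*$ bounds $\|\kappa_j^*(A_j\cdot U)-A_{j-1}\kappa_j^*\|$. This proves the first assertion.

It also shows that $\|\kappa_j^*(A_j\cdot U)\iota_j\|\le C\varepsilon$. So each compression lowers the bottom of the spectrum of $A_j^*A_j$ by at most $C\varepsilon^2$. Finally, $A_j^\sharp$ is a compression of $(U^\sharp)^{\cdot j}$. ∎

Let $G$ be a noise. Let $w_j$ be proportional to $\max(0,K-|j-2K|)$, with $\sum w_j^2=1$. Put $B_j^\pm=(1_X\otimes A_j)v_j^{\pm*}$, and define operators on $X\otimes V$ by
$$\psi_j=\mathrm{Tr}^l_{X_j}\big(B_j^{+*}(G\otimes1)B_j^-\big),\qquad\Psi=\sum_j(-1)^jw_j\psi_j,\qquad h=\Psi+\Psi^*.$$
When $U$ is replaced by $Ue^{i\beta h}$, the first order change in $(U\cdot U)R$ is governed by
$$\partial h=(\rho(h)+1\otimes h)R.$$

**Lemma 2.4.**

(a) $\|h\|\le C$ *and* $E(h^2)=2/\delta+O(\varepsilon)$.

(b) *For positive planar $\Theta$ over $\mathcal P$, both $E(\partial h\,\Theta\,\partial h^*)$ and $E(\partial h^*\,\Theta\,\partial h)$ have norm at most $C\varepsilon^2\tau(\Theta)$. Also $\partial h=O(\varepsilon)$.*

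(c) $\mathrm{Tr}^l_X(h)=0$ *and* $\mathrm{Tr}^r_X(UhU^*)=O(\varepsilon)$.

*Proof.* For $K\le j\le3K$ we have $q^j=O(\varepsilon)$ and $A_j^*A_j=1+O(\varepsilon)$. By (1),
$$[B_j^\pm]=(1+O(\varepsilon))\frac{d_{j\pm1}}{d_j^2},\qquad\mathrm{Tr}^l_{X_j}(B_j^{\pm*}B_j^\pm)=(1+O(\varepsilon))\frac{d_{j\pm1}}\delta.\tag{5}$$
Together with lemma 1.8 this gives (a).

For (b), write $\equiv$ for equality modulo boundedly many elementary operators of level $j$ and size $O(\varepsilon)$. Put $G_j=(1\otimes A_j^*)(G\otimes1)(1\otimes A_j)$. By lemma 2.3, inside the trace below we may replace $\rho(G_j)$ by
$$(1\otimes\iota_j)G_{j+1}(1\otimes\iota_j^*)+(1\otimes\kappa_j)G_{j-1}(1\otimes\kappa_j^*).$$
Using the three parts of lemma 1.2 in turn, we get
$$\rho(\psi_j)R=\mathrm{Tr}^l_{X_j}\big((v_j^+\otimes1)\rho(G_j)(v_j^{-*}\otimes1)(1\otimes R)\big)\equiv(d_{j-1}/d_j)^{1/2}\phi_j,$$
where $\phi_j=\mathrm{Tr}^l_{X_j}\big((\iota_j\otimes1)v^+_{j+1}G_{j+1}\kappa'_{j+1}\big)$.

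On the other hand, insert the definition of $\kappa_{j+1}$ in $\psi_{j+1}$ and move $\iota_j$ around the trace. This gives $(1\otimes\psi_{j+1})R=(d_j/d_{j+1})^{1/2}\phi_j$. Hence
$$\rho(\psi_j)R\equiv(1\otimes\psi_{j+1})R.\tag{6}$$

Apply $\rho$ to (6) and multiply on the left by $1\otimes R^*$. Since the defect is at most $\varepsilon$, we have $(1\otimes R^*)\rho^2(\psi_j)\equiv\psi_j(1\otimes R^*)$. Therefore $\psi_j\equiv\big(1\otimes R^*\rho(\psi_{j+1})\big)(R\otimes1)$, and so
$$R^*\rho(\psi_{j+1})\equiv R^*(1\otimes\psi_j).\tag{7}$$

By (6) and (7), $\partial\Psi$ and $(\partial\Psi^*)^*$ are sums over $j$ of elementary operators of level $j$ and size $C(|w_j-w_{j\pm1}|+\varepsilon w_j)$. The squares of these sizes sum to at most $C(K^{-2}+\varepsilon^2)\le C\varepsilon^2$. Lemma 1.8 gives (b).

The first part of (c) follows from cyclicity and $v_j^{-*}v_j^+=0$. For the second, $(1\otimes U)(R\otimes1)=(U^*\otimes1)(1\otimes R)+O(\varepsilon)$, so
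$$\mathrm{Tr}^r_X(UhU^*)=R^*\rho(h)R+O(\varepsilon)=R^*\partial h-\mathrm{Tr}^l_X(h)+O(\varepsilon).\qquad∎$$

Next we show that $h$ moves everything except scalar matrices. Let $\mathcal D$ be the span of the $p_{xy}$, and let $P_{\mathcal D}$ be the projection onto it, applied entrywise to matrices.

**Lemma 2.5.** *If $c_0$ is small enough, then $\|[h,Y]\|_2\ge c\|Y-P_{\mathcal D}Y\|_2$ for every matrix $Y$ with entries $Y_{ee'}\in L_{t(e)t(e')}$.*

*Proof.* We may assume that $Y$ is bounded, and use $\tau$ in place of the equivalent trace $\tilde\tau$.

*Step 1.* Let $\mathfrak h_{xy}$ be the $L^2$-space of matrices over $\mathcal M$ mapping $(X\otimes V)_{xy}$ to $X\otimes V$. The matrix $Y$ acts on it by left multiplication. The vectors $F^\pm_{nk}=(B_j^\pm)_{nk}^*$ with $s(n)=x$, $s(k)=y$ lie in $\mathfrak h_{xy}$. For each sign they are orthogonal as $(j,n,k)$ varies. Put
$$T_{xy}=(\mu_x\mu_y)^{-1}\sum_j(-1)^jw_j\sum_{n,k}r_n^{-1}|F^+_{nk}\rangle\langle F^-_{nk}|.$$
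By (2),
$$\|[h,Y]\|_2^2=\sum_{x,y}\mu_x\mu_y\big(\|[T_{xy},Y]\|_{HS}^2+\|[T_{xy}^*,Y]\|_{HS}^2\big).$$
By lemma 1.6 and (5), $|T_{xy}^*|=\sum_j\sigma_j\mathcal F_j$. Here $\mathcal F_j$ is the projection onto the $F^+_{nk}$ of level $j$, and $\sigma_j=(1+O(\varepsilon))w_j/d_j$.

For self-adjoint $T$ one has $\|[|T|,Y]\|_{HS}\le\|[T,Y]\|_{HS}$. Applying this to the $2\times2$ matrix with off-diagonal entries $T_{xy},T_{xy}^*$ shows that the bracket above is at least $\|[|T_{xy}^*|,Y]\|_{HS}^2$.

Let $j\in J=[5K/2,11K/4]$. Then $|\sigma_l-\sigma_j|\ge c\sigma_j$ for all $l\ne j$, for the following reasons.

- If $l>j$, then $w_l\le w_j$ and $d_l\ge d_j/q$.
- If $3K/2\le l<j$, then $w_l\ge w_j$ and $d_l\le qd_j$.
- If $K<l<3K/2$, then $w_l\ge w_j/K$ and $d_l\le q^Kd_j$.
- If $l\le K$, then $\sigma_l=0$.

Let $a_{ik}$ be the entries of $A_j$, and let $\mathcal L_j$ be the projection of $L^2(\mathcal M)$ onto the span of the $a_{ik}^*$. Acting entrywise, $\mathcal L_j\ge\mathcal F_j$. For an operator $O$ put $\mathsf a_j(O)=d_{j+1}^{-1}\sum_{n,k}r_n^{-1}\|OF^+_{nk}\|_2^2$. We have shown that
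$$\|[h,Y]\|_2^2\ge c\sum_{j\in J}w_j^2\,\mathsf a_j\big((1-\mathcal L_j)Y\big).$$
The range of $\mathcal L_j$ is invariant under $\mathcal D$, so the right side does not change when we subtract $P_{\mathcal D}Y$. We may thus assume $P_{\mathcal D}Y=0$.

Now $\sum_Jw_j^2\ge c$, and by (5), $\mathsf a_j(Y)=(1+O(\varepsilon))\delta^{-1}\|Y\|_2^2$. It remains to bound $\mathsf a_j(\mathcal L_jY)$ by a strictly smaller multiple of $\|Y\|_2^2$.

*Step 2.* The entries of $F^+_{nk}$ are $(F^+_{nk})_{eg}=\sum_i(v_j^+)_{ne,gi}\,a_{ik}^*$. Consider the matrix $(r_i/r_n)^{1/2}(v_j^+)_{ne,gi}$, with rows $(n,g)$ and columns $(e,i)$. Up to complex conjugation it is a rotation of $v_j^{+*}$. It is therefore a TL morphism on $X\otimes X_j=X_{j+1}\oplus X_{j-1}$ whose squared modulus has trace $d_{j+1}$, and its squared norm is at most $d_{j+1}/d_{j-1}$. Thus
$$\mathsf a_j(\mathcal L_jY)\le d_{j-1}^{-1}\sum_{e,e'}\sum_{i,k}r_i^{-1}\|\mathcal L_j(Y_{ee'}a_{ik}^*)\|_2^2.$$

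Let $y\perp\mathcal D$ and $b=A_j^\sharp\cdot A_j$. Expanding in the orthogonal family $a_{i'k'}^*$ gives
$$\sum_{i,k}r_i^{-1}\|\mathcal L_j(ya_{ik}^*)\|_2^2=(1+O(\varepsilon))\,d_j\sum_{\alpha,\alpha'}\frac{|\tau(yb_{\alpha\alpha'})|^2}{\mu_{t(\alpha)}\mu_{s(\alpha')}},$$
where $\alpha,\alpha'$ run over any graded orthonormal basis of $X_j\otimes X_j$. Choose one adapted to $X_0\oplus X_2\oplus\dots\oplus X_{2j}$.

The $(X_0,X_0)$ component of $b$ is $d_j^{-1}\mathrm{Tr}^l(A_j^*A_j)=1+O(\varepsilon)$. Since $y\perp\mathcal D$, it contributes $O(\varepsilon^2)\|y\|_2^2$ to the last sum. By lemma 1.6 and Bessel's inequality, the other components contribute at most $\|b\|^2d_2^{-1}\|y\|_2^2$. Lemma 2.3 gives $\|b\|^2\le1+Cc_0$, with $C$ independent of $c_0$. Therefore
$$\mathsf a_j(\mathcal L_jY)\le(1+Cc_0+C\varepsilon)\,(qd_2)^{-1}\|Y\|_2^2.$$
Since $qd_2=\delta+q^3>\delta$, a small $c_0$ does what is required. ∎

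**Lemma 2.6.** *There are constants $c_1,\gamma_1,\beta_1>0$ with the following property. If $U$ has gap $\gamma\in[0,\gamma_1]$, then the noise $G$ can be chosen in $\mathcal M$, free from any given separable subalgebra, so that $Ue^{i\beta h}$ has gap $\gamma+c_1\beta^2$ for $0<\beta\le\beta_1$.*

*Proof.* *Choice of the noise.* Put $g=(\delta-2)/4$. It suffices to treat $z$ in a countable dense set of bicontractions. Represent $U$ by connections on the $V^{(m)}$, and let $\chi_m$ be the corresponding operators.

By (3), the trace of a word of length $n$ in $\chi_m,\chi_m^*$, divided by $(\dim V^{(m)})^2$, converges along $\omega$ to
$$\sum\tau(b_{ef})\,\overline{\tau(b_{e'f})}\,\mathrm{Tr}(\tilde z_{e'e}).$$
Here $e,e',f$ are closed paths of length $n$, along which the weights cancel. The box $b$ is a product of $n$ factors $U,U^\sharp$, and $\tilde z$ is a product of $n$ factors $z,z^\sharp$.

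By covariance, the matrix $(\tau(b_{ef}))$ has rank at most $2^{n+1}$. So the sum is at most $C\dim Z\cdot2^n(1+C\varepsilon)^{2n}$ in absolute value. Hence $\mathrm{Re}\,\chi_m$ has only $o((\dim V^{(m)})^2)$ eigenvalues above $\delta-2g$, and so do its compressions.

Let $\mathcal B$ be the spectral subspace for $[\delta-g,\delta]$ of the compression of $\mathrm{Re}\,\chi$ to $L^0\odot Z$. By lemma 1.9 we can choose $\mathcal P$, and $G$ free from it, so that $\mathcal B\subset L^2(\mathcal P)\otimes Z$ for all our $z$.

Let $\xi=\xi_0+\xi_1\in L^0\odot Z$ be a unit vector, with $\xi_0\in\mathcal B$ and $\xi_1\perp\mathcal B$. Write $\Delta_0=\Delta(\xi_0)$, so that $\Delta(\xi)\ge\Delta_0+g\|\xi_1\|^2$. Replacing $U$ by $Ue^{i\beta h}$ conjugates $\rho$ by $e^{-i\beta h}$. The new form is therefore
$$\Delta'(\xi)=\Delta(\xi)+\beta\,\mathrm{Re}\langle i[h,\rho\xi],\zeta\xi\rangle+\tfrac12\beta^2\,\mathrm{Re}\langle[h,\rho\xi],[h,\zeta\xi]\rangle+O(\beta^3).$$

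*The first order term.* Since $E(h)=0$, we have $\langle[h,\rho\xi_0],\zeta\xi_0\rangle=0$. By the second part of lemma 2.4(c),
$$|\langle[h,\rho\xi_1],\rho\xi_0\rangle|\le C\varepsilon\|\xi_1\|.$$

Next write $\zeta=\Xi\Omega$. Here $\Omega\xi$ is the diagonal matrix with entries $r_e^{-1/2}p_{t(e)}\xi$, so $\|\Omega\xi\|^2=\delta\|\xi\|^2$. The contraction $\Xi=(z^\sharp)^*$ acts on $Z$ and on the second edge index, and it commutes with left multiplication by $h$. Since $\mathrm{Tr}^l_X(h)=0$, we have $\langle h\Omega\xi_0,\Omega\xi_1\rangle=0$. So by (4),
$$|\langle h\,\zeta\xi_0,\zeta\xi_1\rangle|=|\langle h(1-\Xi^*\Xi)\Omega\xi_0,\Omega\xi_1\rangle|\le C\Delta_0^{1/2}\|\xi_1\|.$$
Right multiplication by $h$ is treated in the same way, with $z$ acting on the first edge index.

By (4) again, we may exchange $\rho\xi_0$ and $\zeta\xi_0$ at a cost of $(2\Delta_0)^{1/2}$. Altogether
$$|\langle[h,\rho\xi],\zeta\xi\rangle|\le C(\Delta_0^{1/2}+\varepsilon)\|\xi_1\|+C\|\xi_1\|^2.$$

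*The second order term.* Put $\xi'=P_{\mathcal D}\xi_0$ and $\xi''=\xi_0-\xi'$. The map $\zeta$ commutes with $P_{\mathcal D}$. So lemma 2.5 and (4) give
$$\|[h,\zeta\xi_0]\|^2\ge c\|\zeta\xi''\|^2\ge c(\delta\|\xi''\|^2-2\Delta_0).$$

By lemma 1.6, $P_{\mathcal D}D_{ee'}$ sends $\sum_y\varphi(y)p_{s(e)y}$ to $\delta_{ee'}\sum_y(\Pi\varphi)(y)p_{t(e)y}$, where $(\Pi\varphi)(y)=\delta^{-1}\sum_{s(f)=y}r_f\,\varphi(t(f))$. This reversible Markov operator has norm $\theta<1$ on the functions with mean zero on each parity class. Since $\xi'\in L^0\odot Z$, it follows that $\Delta(\xi')\ge\delta(1-\theta)\|\xi'\|^2$.

As $\Delta$ is a bounded positive form, we get $\|\xi'\|^2\le C(\Delta_0+\|\xi''\|^2)$. Consequently
$$\mathrm{Re}\langle[h,\rho\xi],[h,\zeta\xi]\rangle\ge c\|\xi_0\|^2-C\Delta_0-C\|\xi_1\|.$$

*Conclusion.* For small $\beta$, absorb the terms containing $\xi_1$ into $g\|\xi_1\|^2$:
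$$\Delta'(\xi)\ge(1-C\beta^2)\Delta_0+c\beta^2\|\xi_0\|^2+\tfrac g2\|\xi_1\|^2-C\beta^2(\varepsilon^2+\beta).$$
Since $\Delta_0\ge\gamma\|\xi_0\|^2$, this is at least $\gamma+c\beta^2/2$ when $\gamma_1,\beta_1$ and $\varepsilon$ are small. ∎

**Proposition 2.7.** *There is $\gamma>0$ such that for all $n\in\mathbb N$ and $\eta>0$ there are a finite dimensional $V$, a connection $U$ on it and a graded projection $p$ on $V$ with the following properties. Here $\mathrm{tr}$ is the normalized trace.*

(a) $\dim V\ge n$, *and* $|\mathrm{tr}(p_{xy})-\mu_x\mu_y|\le\eta$ *for $x,y$ of equal parity.*

(b) $\|(U\cdot U)R-R\|_2\le\eta$, $\ \mathrm{tr}(1-p)\le\eta$ *and* $\|pU^\sharp p\|\le1+\eta$.

(c) *Let $b=U^{\cdot l}$ with $l\le n$, and let $e,e'$ be paths with the same endpoints. Then the matrix $\big(\mathrm{tr}(b_{ef}b_{e'f'}^*)/\mu_{s(f)}\big)_{f,f'}$ is within $\eta$ of a TL morphism.*

(d) *Let $z$ be a bicontraction with $\dim Z\le n$. If the coordinates of $\xi\in L^0\odot Z$ in a graded orthonormal basis of $Z$ have operator norm at most $n$, then*
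$$2\,\mathrm{Re}\langle\chi^+\xi,\xi\rangle\le(\delta-\gamma)\|\xi\|^2+\eta.$$

*Proof.* Let $t_0>0$ be a small constant. Fix a small $\varepsilon$, then a large integer $N$, and put $\beta=(t_0/N)^{1/2}$. Starting from $U_0$, define $U_{l+1}=U_le^{i\beta h_l}$ by lemma 2.6, with each noise free from everything before it. We show by induction that the defect stays at most $\varepsilon$ for $l\le N$.

We have $U_{l+1}\cdot U_{l+1}=(U_l\cdot U_l)e^{i\beta\rho(h_l)}e^{i\beta(1\otimes h_l)}$. So the increment of $(U_l\cdot U_l)R$ is
$$(U_l\cdot U_l)\big(i\beta\,\partial h_l-\tfrac12\beta^2Q_l\big)+O(\beta^3),\qquad Q_l=(1\otimes h_l^2-\rho(h_l^2))R+2\rho(h_l)\,\partial h_l.$$
By lemma 2.4, $E(Q_l)=O(\varepsilon)$. These expectations contribute $O(t_0\varepsilon)$ to the sum of the increments.

Norms depend only on joint distributions, so we may regard the noises as the unit increments of a free Brownian motion. Each $Q_l-E(Q_l)$ is then a stochastic integral over $[l,l+1]$, with integrand bounded in terms of $K$. The inequality $\|\int\Phi\sharp dS\|\le2\sqrt2\,(\int\|\Phi\|^2dt)^{1/2}$ of [BS, Theorem 3.2.1] shows that these terms contribute at most $C_K\beta^2\sqrt N\le C_K\beta$.

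For the first order terms we need a constant independent of $K$, and we repeat the proof of that inequality. The partial sums of $(U_l\cdot U_l)\partial h_l$ are the values at integer times of a stochastic integral. Let $Y_t$ be the self-adjoint $2\times2$ matrix with this integral and its adjoint off the diagonal. It is planar in a covariant system which is free from the future increments. By lemma 2.4(b), the covariance map $\mathcal V_t$ of $dY_t$ satisfies $\|\mathcal V_t(|Y_t|^i)\|\le C\varepsilon^2\tau(|Y_t|^i)$.

Put $m_i=\tau(|Y_t|^i)/\tau(1)$. The free Itô formula, followed by Cauchy–Schwarz for the odd $i$, gives
$$m_{2l}'\le C\varepsilon^2l\sum_{i=0}^{2l-2}m_im_{2l-2-i}\le2C\varepsilon^2l\sum_{i=0}^{l-1}m_{2i}m_{2l-2-2i}.$$
By the Catalan recursion, $m_{2l}\le4^l(2C\varepsilon^2t)^l$, and so $\|Y_t\|\le C\varepsilon\sqrt t$.

The defect is thus at most $C(\sqrt{t_0}+t_0)\varepsilon+C_K\beta$. This is less than $\varepsilon$ if $t_0$ is a small constant and $N$ is large. We also require $c_1t_0\le\gamma_1$. Then $U_N$ has gap $c_1t_0$, which does not depend on $\varepsilon$.

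Put $\gamma=c_1t_0/2$. Given $z$, replace its entries on edges starting in $I_1$ by those of $z^\sharp$. This does not change $\chi^+$, and it gives $\mathrm{Re}\,\chi=2\,\mathrm{Re}\,\chi^++O(\varepsilon)$. So for $U_N$ we have $2\,\mathrm{Re}\,\chi^+\le\delta-\gamma$ on $L^0\odot Z$.

Now take $\varepsilon$ much smaller than $\eta$, and represent $U_N$ by connections on the $V^{(m)}$. For $\omega$-almost all $m$, properties (a), (c) and the first part of (b) hold. So does (d), since the bicontractions of bounded dimension form a compact set, and bounded counterexamples would have a limit in $\mathcal M$.

Finally, the spectral subspace of $|U^\sharp|$ above $1+\eta$ has dimension $o(\dim V^{(m)})$. Let $1-p$ be the projection onto the span of the graded components in $V^{(m)}$ of its vectors. This gives the rest of (b). ∎

We can now define the subfactors. Fix a small constant $\eta>0$ and put $\eta_m=2^{-m}\eta$. Choose $(V_m,U_m,p_m)$ inductively by proposition 2.7, with parameters $\eta_m$ and
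$$n_m=(m\,\pi_{m-1})^5,\qquad\text{where }\pi_m=\prod_{i\le m}\dim V_i.$$
For an infinite set $S$, let $W_m$ be the tensor product, in increasing order, of the $V_i$ with $i\in S$ and $i\le m$. Put
$$B_{n,m}=\bigoplus_yB\Big(\bigoplus_{x\in I_0}(W_m\otimes X^{\otimes n})_{xy}\Big),$$
with trace weights proportional to $\mu_y$. Embed $B_{n,m}$ in $B_{n+1,m}$ by $b\mapsto b\otimes1$. For $m\in S$, embed $B_{n,m-1}$ in $B_{n,m}$ by $b\mapsto\mathrm{Ad}(1\otimes U_m^{\cdot n})(b\otimes1)$. These maps commute and preserve the traces. Let $B_n$ be the tracial closure of $\bigcup_mB_{n,m}$, and put $N_S=B_0$, $M_S=B_1$.

**Lemma 2.8.** *$N_S\subset M_S$ is an inclusion of hyperfinite II$_1$ factors with index $\lambda$ and principal graph $A_\infty$.*

*Proof.* By (a), the entries of each inclusion matrix of $B_{n,m-1}\subset B_{n,m}$, $m\in S$, have uniformly bounded ratios. So the $B_n$ are hyperfinite II$_1$ factors. The inequality $E_{B_{n,m}}(b)\ge\lambda^{-1}b$ for positive $b\in B_{n+1,m}$ passes to the limit. Hence $[B_{n+1}:B_n]\le\lambda$ by [PP].

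By (b), the projections $1\otimes\delta^{-1}RR^*\in B_{n+2,m}$ converge in 2-norm to a projection $e_n$. It commutes with $B_n$, and it satisfies $E_{B_{n+1}}(e_n)=\lambda^{-1}$ and $e_nbe_n=E_{B_n}(b)e_n$ for $b\in B_{n+1}$. By [PP], $[B_{n+2}:B_{n+1}]=\lambda$, and $B_{n+2}$ is the basic construction for $\{e_n\}'\cap B_{n+1}=B_n\subset B_{n+1}$. So $(B_n)$ is a Jones tower of index $\lambda$.

Let $b\in B_0'\cap B_n$ and $b_m=E_{B_{n,m}}(b)$. Then $b_m\in B_{0,m}'\cap B_{n,m}$, so $b_m=1\otimes a_m$ for a graded endomorphism $a_m$ of $X^{\otimes n}$.

Let $m\in S$. The expectation of $b_{m-1}$ onto $B_{0,m}'\cap B_{n,m}$ is a normalized partial trace of $\mathrm{Ad}(1\otimes U_m^{\cdot n})(1\otimes a_{m-1}\otimes1)$. By (a) and (c), its distance to the TL morphisms tends to $0$. Its distance to $b_m$ is at most $\|b_m-b_{m-1}\|_2$, which also tends to $0$. Hence $b$ lies in the algebra generated by the Jones projections. ∎

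Let $\mathcal N_m$ be the algebra of operators on $W_m$ which preserve the right grading, and let $\mathcal N$ be the tracial limit of these algebras. Then $N=N_S$ is the even part of $\mathcal N$. Conjugating by the connection of $W_m$ identifies $M=M_S$ with the matrices $(Y_{ee'})$, where $s(e),s(e')\in I_0$ and $Y_{ee'}\in p_{t(e)}\mathcal Np_{t(e')}$. The inclusion becomes $a\mapsto(D_{ee'}(a))$.

By 1.10,
$$L:=L^2(\mathcal N)=L^2(\mathcal N_0)\oplus\bigoplus_{m\in S}\mathcal H_m,\qquad\mathcal H_m=W_{m-1}\otimes L^0(V_m)\otimes\bar W_{m-1}.$$
Each $D_{ee'}$ preserves every $L^2(\mathcal N_m)$. By (3) and (b), the adjoint box of $V_m$ preserves the span of the $p_x$ up to $O(\eta_m)$. Hence
$$\|E_{\mathcal N_{m-1}}D_{ee'}|_{\mathcal H_m}\|\le C\eta_m.\tag{8}$$

Let $\mathcal T=C^*(M,e_N,JMJ)\subset B(L^2M)$. Call a sequence of finite dimensional subalgebras $Q_k\subset M$ *Følner* if the projections $P_k$ onto $L^2(Q_k)$ satisfy $\|[P_k,T]\|_{HS}=o(\|P_k\|_{HS})$ for all $T\in\mathcal T$. This notion is preserved by isomorphisms of subfactors.

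The sequence $(B_{1,k})$ is Følner. Indeed, (8) gives $\|[P_k,e_N]\|\to0$. Moreover $P_k$ commutes with $B_{1,k}$ on both sides, and $\|aP_k\|_{HS}\le C\|a\|_2\|P_k\|_{HS}$ for $a\in M$, because the minimal central projections of $B_{1,k}$ have trace at least $c$.

**Lemma 2.9.** *Let $(Q_k)$ be a Følner sequence in $M_S$, indexed by an infinite set of integers $k$. Suppose that $\dim Q_k\le C(k\pi_k)^2$ and that $\|a\|\le Ck\pi_k\|a\|_2$ for $a\in Q_k$. Then $\dim Q_k/\dim\mathcal N_k$ does not tend to infinity.*

*Proof.* Suppose it does. Along an ultrafilter, $\varphi(T)=\lim\mathrm{Tr}(P_kT)/\dim Q_k$ is a trace on $\mathcal T$. Uniqueness of the trace on a II$_1$ factor gives
$$\varphi(aJb^*J)=\tau(a)\tau(b)\quad(a,b\in M),\qquad\varphi(e_NaJb^*J)=\lambda^{-1}\tau(a)\tau(b)\quad(a,b\in N).$$

Define isometries $j_{xx'}:L_{xx'}\to L^2M$, up to normalization, as follows. For $x,x'\in I_0$, use the inclusion $N\subset M$. For $x,x'\in I_1$, choose edges ending at $x$ and $x'$, and use the corresponding matrix entry. The formulas for $\varphi$ give
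$$\sum_{x,x'\in I_0}\mu_x\mu_{x'}\varphi(j_{xx'}j_{xx'}^*)=\sum_{x,x'\in I_1}\mu_x\mu_{x'}\varphi(j_{xx'}j_{xx'}^*)=\Big(\frac{\sigma}{\delta\sum_{I_0}\mu_x}\Big)^2=:\alpha.$$

Let $p=\bigotimes_{m\in S}p_m\in\mathcal N$, and let $\mathbf p$ be the projection $a\mapsto pap$ on $L$. By (b), $1-p$ has trace $O(\eta)$. By (b) and 1.10, the compression of the adjoint box by $\mathbf p$ is a bicontraction up to a factor $1+O(\eta)$. For $s(e),s(e')\in I_0$ the operators
$$T_{ee'}=j_{s(e)s(e')}\,\mathbf p\,k_{ee'}\,\mathbf p\,j_{t(e)t(e')}^*$$
belong to $\mathcal T$, being products of $e_N$ with left and right multiplications.

Put $Z_{x'x}=\overline{L^2(Q_k)}$ for all $x,x'$ of equal parity. Let $z$ be the mirror image of the box $(P_kT_{ee'}P_k)$, divided by $1+O(\eta)$ so that it is a bicontraction. Identifying $L_{xx'}\otimes Z_{x'x}$ with Hilbert–Schmidt operators, define $\xi\in L\odot Z$ by
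$$\xi_{xx'}=(\mu_x\mu_{x'})^{1/2}\,\mathbf p\,j_{xx'}^*P_k.$$
Then $\|\xi\|^2/\dim Q_k\to2\alpha+O(\sqrt\eta)$. The Følner condition gives
$$\frac{\langle\chi^+\xi,\xi\rangle}{\dim Q_k}\to(1+O(\eta))\sum_{e,e'}\mu_{s(e)}\mu_{t(e')}\,\varphi(T_{ee'}T_{ee'}^*)=\delta\alpha+O(\sqrt\eta),$$
where the last step uses $\sum D_{ee'}^*D_{ee'}=\delta$. Thus
$$2\,\mathrm{Re}\langle\chi^+\xi,\xi\rangle\ge(\delta-C\sqrt\eta-o(1))\|\xi\|^2.\tag{9}$$

The component of $\xi$ in $L^2(\mathcal N_k)\odot Z$ has squared norm at most $C\dim\mathcal N_k=o(\|\xi\|^2)$. For $m\in S$ with $m>k$, let $\xi_m$ be its component in $\mathcal H_m\odot Z$. Regard $\xi_m$ as a vector in $L^0(V_m)\odot Z'$, where $Z'=\bar W_{m-1}\otimes Z\otimes W_{m-1}$.

Since $\xi=p\xi p$, the vector $\xi_m$ is supported on $\bigotimes_{i\in S,\,i<m}p_i$ in both copies of $W_{m-1}$. Compressed to that subspace, the box on $Z'$ is a bicontraction up to a factor $1+O(\eta)$. For large $k$, both $\dim Z'$ and the operator norms of the coordinates of $\xi_m$ are at most $n_m$. So (d) applies to every $\xi_m$.

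Summing over $m$ and using (8) for the off-diagonal terms, we get
$$2\,\mathrm{Re}\langle\chi^+\xi,\xi\rangle\le(\delta-\gamma+C\eta+o(1))\|\xi\|^2.$$
This contradicts (9) if $\eta$ was chosen small enough. ∎

*Proof of theorem 2.1.* Lemma 2.8 gives the index and the principal graph.

Suppose that $S'\setminus S$ is infinite and that $N_{S'}\subset M_{S'}$ is isomorphic to $N_S\subset M_S$. For $k\in S'\setminus S$, let $Q_k\subset M_S$ be the image of the algebra $B_{1,k}$ built from $S'$. This sequence is Følner, and it satisfies the two upper bounds in lemma 2.9.

Since $k\in S'$, we have $\dim Q_k\ge c(\dim V_k)^2\ge c\,n_k^2$. Since $k\notin S$, the algebra $\mathcal N_k$ built from $S$ has dimension at most $C\pi_{k-1}^2$. So $\dim Q_k/\dim\mathcal N_k\to\infty$, contrary to lemma 2.9.

Finally, write $\mathcal R$ as the closure of an increasing union of matrix algebras $\mathcal R_k$ with $\dim\mathcal R_k\le k^2$. Then $(B_{1,k}\otimes\mathcal R_k)$ is Følner for $N_S\bar\otimes\mathcal R\subset M_S\bar\otimes\mathcal R$, and $\dim(B_{1,k}\otimes\mathcal R_k)/\dim\mathcal N_k\to\infty$. By lemma 2.9, this inclusion is not isomorphic to $N_S\subset M_S$. ∎
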